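\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ind}{\mathrm{ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\R}{\mathbb{R}}

\title{Homoclinic tangencies and the indices of periodic points in
$C^1$-generic homoclinic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, $C^1$-generically and in any dimension, a homoclinic class
containing a transitive hyperbolic set with a homoclinic tangency contains
periodic points of two consecutive indices. No assumption is made on Jacobians
or on dominated splittings. Consequently, every diffeomorphism with a
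$C^1$-robust homoclinic tangency is approximated by diffeomorphisms with a
robust heterodimensional cycle. We also describe the index set of a generic
wild homoclinic class in terms of the volumes that its periodic orbits expand
and contract.
\end{abstract}

\setcounter{section}{-1}
\section{Notations}

\subsection{Periodic points and homoclinic classes}
Throughout, $M$ is a closed Riemannian manifold of dimension $d\ge 2$, and
$\mathrm{Diff}^1(M)$ carries the $C^1$-topology. The orbit of $x$ is $\cO(x)$.
The {\it index} of a hyperbolic periodic point, or of a transitive hyperbolic
set, is the dimension of its unstable bundle. For a hyperbolic periodic point
$P$ of $f$, we write $P(g)$ for its continuation, $H(P)$ for its homoclinic
class, and $\ind(H(P))$ for the set of indices of the hyperbolic periodic
points in $H(P)$.

The Lyapunov exponents of a periodic point or of an ergodic measure are
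$\chi_1\le\dots\le\chi_d$, and $\chi=(\chi_1,\dots,\chi_d)$. A periodic point
{\it expands a $k$-volume} if its $k$ largest exponents have positive sum. It
{\it contracts a $k$-volume} if its $k$ smallest exponents have negative sum.
It is {\it volume-expanding} if it expands a $d$-volume.

\subsection{Hyperbolic sets and dominated splittings}
An invariant splitting $E\oplus F$ into non-trivial bundles over a compact
invariant set is {\it dominated of type $i$} if $\dim E=i$ and
$\|df^n|_{E(x)}\|\,\|df^{-n}|_{F(f^n(x))}\|<1/2$ for some $n\geq 1$ and all $x$.
The class $H(P)$ is {\it wild} if, for all $g$ near $f$, the class of $P(g)$
has no dominated splitting.

Let $\Lambda$ be a transitive hyperbolic set, not necessarily locally maximal.
The shadowing lemma gives the following standard facts.
\begin{itemize}
\item[(H)] The set $\Lambda$ is a Hausdorff limit of periodic orbits. There
are a neighborhood $U$ of $\Lambda$ and a periodic point $P$ such that, for all
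$g$ near $f$, the maximal invariant set of $g$ in $U$ is hyperbolic and every
periodic orbit of $g$ in $U$ is homoclinically related to $P(g)$.
\end{itemize}
In particular $\Lambda\subset H(P)$. We call $H(P)$ the {\it class of $\Lambda$}.

\subsection{Tangencies and robust cycles}
A {\it tangency point} of $\Lambda$ is a point $z$ of non-transverse
intersection of $W^u(x)$ and $W^s(x')$, with $x,x'\in\Lambda$. If there is one,
$\Lambda$ has a {\it homoclinic tangency}. In this situation we always put
\[ Z:=\Lambda\cup\cO(z). \]
This set is compact, and $z\notin\Lambda$. Two transitive hyperbolic sets of
different indices form a {\it heterodimensional cycle} if the unstable set of
each meets the stable set of the other. They then lie in one chain recurrence
class. A tangency or a cycle is {\it robust} if the continuations of the sets
have one for every $g$ near $f$.

\section{Introduction}

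All periodic points of a hyperbolic homoclinic class have the same index.
For a general class of a $C^1$-generic diffeomorphism, the index set is an
interval of integers \cite{ABCDW}. Lack of domination is known to produce
infinitely many sinks or sources near a class \cite{BDP} and, after
perturbation, homoclinic tangencies inside it \cite{G1}. This leads to the
question: {\it which failures of hyperbolicity force the index set to have more
than one element?}

Shinohara \cite{Sh1} proved that, generically in dimension three, a wild class
containing a volume-expanding saddle of index one also contains a saddle of
index two. Bonatti, Crovisier, D\'iaz and Gourmelon \cite{BCDG} extended this
to a saddle of stable dimension $s\ge2$ in any dimension. They assume that
the class has no domination of types $s$ and $s-1$, and that
$\chi_s+\chi_{s+1}$ is non-negative, or arbitrarily close to $0$, on some
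homoclinically related saddles (see Lemma \ref{bcdg}). Two kinds of classes
escape these results: those with a strong stable bundle, and those whose saddles
are sectionally dissipative. Both appear among the remaining cases listed in
\cite[Proposition 1.4]{CCGWY}.

Our main result makes no assumption on exponents or on domination.

\begin{theorem}\label{main}
For $C^1$-generic diffeomorphisms of a closed manifold, if a transitive
hyperbolic set $\Lambda$ of index $u$ has a homoclinic tangency, then the class
of $\Lambda$ contains a periodic point of index $u-1$ or $u+1$. Moreover, it
contains two transitive hyperbolic sets, of indices $u$ and $u\pm1$, that form
a robust heterodimensional cycle.
\end{theorem}

\begin{corollary}\label{cor3}
For $C^1$-generic diffeomorphisms in dimension three, if $H(P)$ contains a
transitive hyperbolic set with a homoclinic tangency, then
$\ind(H(P))=\{1,2\}$.
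\end{corollary}

The hypotheses of \cite{Sh1}, and those of \cite[Theorem 1]{BCDG}, generically
imply ours, because the latter theorem also produces a robust tangency in the
class. So Corollary \ref{cor3} contains the three-dimensional cases of both
results; its proof does use \cite{BCDG}. Theorem \ref{main} is also a converse to
the theorem of Bonatti and D\'iaz \cite{BD2}, which obtains robust tangencies
from several indices and lack of domination. On a surface a non-trivial class
has only one index, so Theorem \ref{main} says that generically no transitive
hyperbolic set has a tangency. This case is due to Moreira \cite{M}.

The theorem also bears on the strong forms of the Palis conjecture. It is
observed in \cite{BCDG} that all known robust tangencies come with robust
heterodimensional cycles, with a reference to \cite[Conjecture 6]{B}. Up to
approximation, this is always so.

\begin{theorem}\label{robust}
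Every diffeomorphism with a $C^1$-robust homoclinic tangency is a $C^1$-limit
of diffeomorphisms with a robust heterodimensional cycle.
\end{theorem}

Thus the conjectured density of ``hyperbolicity, a robust tangency or a robust
cycle'' \cite[Conjecture 1]{BD2} is equivalent to the apparently stronger
density of ``hyperbolicity or a robust cycle'' asked for in \cite{BD1}.

The main new step concerns sectionally dissipative hyperbolic sets, whose
tangencies we remove in any dimension. From Moreira \cite{M}, who follows
Ures \cite{U}, we take the idea of building a large distortion out of small
perturbations along a wandering piece of orbit. Moreira separates two regular
Cantor sets. In higher dimension one of the two sets is a projection of a
non-conformal Cantor set, and we only know that its box dimension is less than
one. Lemma \ref{line} shows that this is enough.

In dimension greater than three a wild class may omit some indices \cite{Sh2}.
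The next theorem says exactly which ones occur.

\begin{theorem}\label{formula}
For $C^1$-generic diffeomorphisms, let $H(P)$ have no dominated splitting and
let $1\le k\le d-1$. Then $k\in\ind(H(P))$ if and only if $H(P)$ contains a
periodic point that expands a $k$-volume and a periodic point that contracts a
$(d-k)$-volume. In particular, if $H(P)$ contains a volume-expanding point of
index $j$, then it contains points of all the indices $j,\dots,d-1$.
\end{theorem}

For $d=3$ and $j=1$ the last assertion is the theorem of \cite{Sh1}. The proof
combines \cite{BCDG} with the work of Bochi and Bonatti \cite{BB}, who asked for
results of this kind inside a class.

We do not settle the following question, which is the strongest conceivable
form of the theorem of \cite{Sh1}.

\begin{problem}
In dimension three, does every wild class of a $C^1$-generic diffeomorphism have
index set $\{1,2\}$?
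\end{problem}

By \cite{BCDG}, the saddles of a counterexample would be uniformly sectionally
dissipative for $f$ or $f^{-1}$. By Theorem \ref{main}, none of its transitive
hyperbolic subsets could have a tangency. What is left is an analogue of Smale's
density conjecture for surfaces. Our method does not reach it, since it uses
that the orbit of a tangency point is not recurrent.

Section \ref{outline} reduces Theorems \ref{main} and \ref{robust} to three
propositions. These are proved in Sections \ref{removal} and \ref{strong}.
Section \ref{indexset} proves Theorem \ref{formula}.

\section{Outline of the proof}\label{outline}

We shall restrict $f$ to locally invariant submanifolds. So, in the next
definition and in Proposition \ref{p-remove}, $f$ is only a $C^1$-embedding of an
open neighborhood of $Z$ into a smooth Riemannian manifold $N$. A
{\it perturbation} of $f$ is a map $f\circ\varphi$, where $\varphi$ is a
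$C^1$-diffeomorphism supported in a fixed compact neighborhood of $Z$.

For a map $g$, a compact set $O$ and an integer $m\geq1$, let $T(g,O,m)$ be the
set of points $y$ whose whole orbit is defined and such that:
\begin{itemize}
\item $g^j(y)\in O$ whenever $|j|\ge m$;
\item some unit vector $w$ at $y$ satisfies $\|dg^j(w)\|\le m$ for all
$j\in\mathbb{Z}$.
\end{itemize}
This set increases with $O$ and $m$. If $O$ is a neighborhood of $\Lambda$, a
tangency point of $\Lambda$ belongs to $T(f,O,m)$ for all large $m$.

\begin{definition}
A tangency point $z$ of $\Lambda$ is {\it removable} if $\Lambda$ has a compact
neighborhood $O$ with the following property. For every $m$ there is a
neighborhood $D$ of $z$ such that $f$ is a $C^1$-limit of perturbations $g$ with
$T(g,O,m)\cap D=\emptyset$.
\end{definition}

Note that $D$ does not depend on the size of the perturbation, and that the
definition is unchanged when $f$ is replaced by $f^{-1}$.

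\begin{proposition}\label{p-remove}
Let $\Lambda$ be a transitive hyperbolic set of index one. Assume that either
\begin{enumerate}
\item[(a)] the two largest exponents of every ergodic measure on $\Lambda$ have
negative sum, or
\item[(b)] $\dim N=2$.
\end{enumerate}
Then every tangency point of $\Lambda$ is removable.
\end{proposition}

The other two propositions reduce the general case to this one. They concern a
diffeomorphism $f$ of $M$, a transitive hyperbolic set $\Lambda$ with a tangency
point $z$, and the point $P$ of (H). A {\it strong stable connection} is a pair
of distinct points of $Z$ on one strong stable manifold. Strong unstable
connections are defined likewise. For a saddle $P$ of stable dimension
$s\geq2$, consider the property:
\begin{itemize}
\item[(S)] $f$ is a limit of diffeomorphisms $g$ having a saddle $R$,
homoclinically related to $P(g)$, whose $(s-1)$-dimensional strong stable
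manifold meets $W^u(\cO(R))$ outside $\cO(R)$.
\end{itemize}

\begin{proposition}\label{p-strong}
Let $\Lambda$ have stable dimension $s\ge2$. If $Z$ has a dominated splitting
$E^{ss}\oplus F$ of type $s-1$ and a strong stable connection, then (S) holds.
\end{proposition}

Here $E^{ss}$ is uniformly contracted, since it lies in $E^s$ over $\Lambda$ and
$\Lambda$ carries all the invariant measures of $Z$.

\begin{proposition}\label{p-lift}
Let $S$ be a $C^1$-submanifold containing $Z$ in its interior, such that $f$
maps a neighborhood of $Z$ in $S$ into $S$. Assume that there is an invariant
splitting $T_ZM=E^{ss}\oplus T_ZS\oplus E^{uu}$, with $E^{ss}$ uniformly
contracted and $E^{uu}$ uniformly expanded (either may be trivial). Give $S$ a
compatible smooth structure and metric. Then $z$ is a tangency point of $\Lambda$
for $f|_S$. If it is removable for $f|_S$, it is removable for $f$.
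\end{proposition}

We quote two results.

\begin{lemma}[Theorem 1 of \cite{BCDG} and the remark after it]\label{bcdg}
Let $P$ be a saddle of stable dimension $s\ge2$ with
$\chi_s(P)+\chi_{s+1}(P)\ge0$, and let $H(P)$ have no dominated splitting of
type $s$. Assume that $H(P)$ has no dominated splitting of type $s-1$, or that
(S) holds. Then $f$ is a limit of diffeomorphisms $g$ with a robust
heterodimensional cycle between two transitive hyperbolic sets, one containing
$P(g)$ and the other a saddle of stable dimension $s-1$.
\end{lemma}

\begin{lemma}[Main Theorem of \cite{BC2} and its corollaries]\label{center}
Let a compact invariant set $Z$ have a dominated splitting
$E^{ss}\oplus E^c\oplus E^{uu}$, with $E^{ss}$ uniformly contracted and $E^{uu}$
uniformly expanded (either may be trivial). If $Z$ has no strong stable and no
strong unstable connection, then it lies in the interior of a locally invariant
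$C^1$-submanifold tangent to $E^c$ on $Z$.
\end{lemma}

We use the following generic properties.
\begin{enumerate}
\def\labelenumi{($\cR_{\theenumi}$)}
\item Every periodic point is hyperbolic, and its chain recurrence class is its
homoclinic class \cite{BC1}.
\item For every ergodic measure $\mu$ there are periodic orbits that converge to
its support in the Hausdorff topology and whose vectors $\chi$ converge to
$\chi(\mu)$ \cite[Theorem 3.8]{ABC}.
\item For every class, the index set is an interval, and the closure of the set
of vectors $\chi$ of its periodic points is convex \cite{ABCDW}.
\item A saddle $P$ has each of the following properties as soon as $P(g)$ has
it for some $g$ arbitrarily close to $f$:
\begin{itemize}
\item it is homoclinically related to a saddle whose vector $\chi$ lies in a
given open rational box, or in a given half-space
$\{\pm(\chi_i+\chi_{i+1})>0\}$;
\item it lies in a transitive hyperbolic set forming a robust cycle with one
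that contains a saddle of a given index.
\end{itemize}
\item No tangency point of a transitive hyperbolic set is removable.
\end{enumerate}

Property $(\cR_4)$ is generic because it involves countably many open
conditions on countably many local continuations, and the boundary of an open
set is nowhere dense.

For $(\cR_5)$, fix a countable family of compact sets that contains a basis of
neighborhoods of every compact subset of $M$. For $O,D$ in this family and
$m\ge1$, the set $\{g: T(g,O,m)\cap D=\emptyset\}$ is open, since the condition
$y\in T(g,O,m)$ is closed in $(g,y)$. A generic $f$ is in the boundary of none of
these sets. Suppose that such an $f$ had a removable tangency point $z$. Shrink
$O$ to a member of the family, choose $m$ with $z\in T(f,O,m)$, and shrink $D$ to
a member of the family. Then $f$ is in the boundary of the corresponding set,
a contradiction.

\begin{proof}[Proof of Theorem \ref{main}]
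Let $f$ satisfy $(\cR_1)$--$(\cR_5)$, let $z$ be a tangency point of $\Lambda$,
and put $s=d-u$. By $(\cR_1)$ we have $Z\subset H(P)$. A dominated splitting of
type $s$ over $Z$ would be tangent at $z$ to the stable and unstable manifolds,
which are not transverse. So $H(P)$ has no dominated splitting of type $s$.

Suppose that no saddle homoclinically related to $P$ lies in a transitive
hyperbolic set forming a robust cycle with one that contains a saddle of index
$u\pm1$. By $(\cR_1)$, it suffices to reach a contradiction.

\smallskip
{\it Claim. If $s\geq2$ and some ergodic measure on $\Lambda$ has
$\chi_s+\chi_{s+1}\ge0$, then $Z$ has a dominated splitting of type $s-1$ and no
strong stable connection.}
\smallskip

By $(\cR_2)$, for every $\delta>0$ the neighborhood $U$ of (H) contains a periodic
orbit with $\chi_s+\chi_{s+1}>-\delta$. Use Franks' lemma to multiply the
derivative along it by $e^{\delta}$. The sum becomes positive, and by (H) the
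orbit stays homoclinically related to the continuation of $P$. By $(\cR_4)$,
$f$ itself has a saddle $Q$ homoclinically related to $P$ with
$\chi_s(Q)+\chi_{s+1}(Q)>0$. By our supposition and $(\cR_4)$, the conclusion of
Lemma \ref{bcdg} fails for $Q$. Hence $H(P)$ has a dominated splitting of type
$s-1$, and (S) fails. Proposition \ref{p-strong} now gives the claim.

The claim also holds for $f^{-1}$. There are three cases.
\begin{enumerate}
\item {\it Every ergodic measure on $\Lambda$ has $\chi_s+\chi_{s+1}<0$.} If $u=1$,
put $S=M$. Otherwise, the claim for $f^{-1}$ and Lemma \ref{center} give a locally
invariant submanifold $S$ of dimension $s+1$, transverse to $E^{uu}$. The exponents
of $f|_S$ are $\chi_1,\dots,\chi_{s+1}$, so hypothesis (a) of Proposition
\ref{p-remove} holds in $S$.
\item {\it Every ergodic measure on $\Lambda$ has $\chi_s+\chi_{s+1}>0$.} This is
case 1 for $f^{-1}$.
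\item {\it Neither of these holds.} Then $Z$ has a dominated splitting
$E^{ss}\oplus E^c\oplus E^{uu}$ with $\dim E^{ss}=s-1$ and $\dim E^{uu}=u-1$, and no
strong connection, by the claim for $f$ and for $f^{-1}$. Lemma \ref{center} gives
a locally invariant surface $S$, in which hypothesis (b) holds.
\end{enumerate}
In each case $z$ is removable, by Propositions \ref{p-remove} and \ref{p-lift}.
This contradicts $(\cR_5)$.
\end{proof}

Corollary \ref{cor3} follows, because a class containing a saddle contains no sink
or source. For Theorem \ref{robust}, apply Theorem \ref{main} to the continuation
of the hyperbolic set for nearby generic diffeomorphisms.

\section{Removal of a tangency}\label{removal}

\subsection{Strategy for the proof of Proposition \ref{p-remove}}

Near $z$ the stable leaves are level sets of a function $X$, at levels forming a
porous set $K$. A tangency occurs at a level that is also a critical value of $X$
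along an unstable leaf. Once $X$ is smoothed, these critical values form a set
$V$ of dimension less than one. We move $K$ off $V$ by a map with tiny
displacement and bounded distortion, and we spread this distortion over many
iterates.

A compact set $K\subset\R$ is {\it $c$-porous} if every interval of length
$\rho\le1$ contains an open interval of length $c\rho$ disjoint from $K$. We write
$\overline{\dim}$ for the upper box dimension and $U_b$ for the closed
$b$-neighborhood of $\Lambda$. A perturbation is {\it smooth} if it is $C^\infty$
on a fixed neighborhood of $Z$. Smooth perturbations accumulate on $f$.

\begin{lemma}\label{leaves}
Under the hypotheses of Proposition \ref{p-remove}, there is $b>0$ such that, for
every large $m$, there are a chart around $z$ and compact neighborhoods
$D\subset\mathrm{int}\,D'$ of $z$ in it with
\begin{equation}\label{disj}
D'\cap U_{2b}=\emptyset,\qquad f^j(D')\cap D'=\emptyset\quad(0<j\le m),
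\end{equation}
and with the following property. Let $F$ be a smooth perturbation close enough to
$f$, and put
\begin{align*}
B&=\{y\in D' : F^j(y)\in U_{2b}\text{ for all } j\ge m\},\\
A&=\{y\in D' : F^{-j}(y)\in U_{2b}\text{ for all } j\ge m\}.
\end{align*}
For $y\in B$, let $E^s(y)$ be the hyperplane of vectors with bounded forward
orbit. For $y\in A$, let $E^u(y)$ be the line of vectors with bounded backward
orbit. Then:
\begin{enumerate}
\item There are a $C^1$-function $X$ on the chart and a porous set $K$ such that
$X(y)\in K$ and $\ker dX(y)=E^s(y)$ for all $y\in B$.
\item There is $\beta<1$ such that, for every $C^\infty$-function $Y$ on the
chart, the set
\[ V(Y)=\{Y(y) : y\in A,\ dY|_{E^u(y)}=0\} \]
satisfies $\overline{\dim}\,V(Y)\le\beta$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{line}
Given $c\in(0,1)$ and $\beta<1$, there is $L>1$ with the following property. For
every $c$-porous set $K$, every bounded set $V\subset\R$ with
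$\overline{\dim}\,V\le\beta$ and every $\delta>0$, there is a smooth
diffeomorphism $h$ of $\R$ such that
\[ L^{-1}\le h'\le L,\qquad |h-\id|\le\delta,\qquad h(K)\cap V=\emptyset. \]
\end{lemma}

\begin{lemma}\label{level}
Let $Y$ be a $C^1$-function without critical points on an open set $G\subset N$,
and let $B_0\subset G$ be compact. There is a neighborhood $G'$ of $B_0$ such that,
for every small $\varepsilon>0$, there is $\delta>0$ with the following property.
If a $C^1$-function $\omega$ on $G$ satisfies $|\omega|\le\delta$ and
$\|d\omega\|\le\varepsilon\|dY\|$ at every point, then there is a diffeomorphism
$\varphi$, compactly supported in $G$, with
\[ Y\circ\varphi=Y+\omega\ \text{ on }G',\qquad \|d\varphi-\mathrm{Id}\|\le3\varepsilon. \]
Its $C^0$-distance to the identity tends to $0$ with $\sup|\omega|$.
\end{lemma}

Here nearby tangent spaces are identified by parallel transport.

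\begin{proof}[Proof of Proposition \ref{p-remove}]
We take $O=U_b$. Since $T(g,O,m)$ increases with $m$, we may assume that $m$ is
large. Let $D$ and $D'$ be given by Lemma \ref{leaves}. Fix a smooth $F$ as close
to $f$ as we like; it also satisfies \eqref{disj}. It suffices to approximate $F$
by maps $g$ with $T(g,O,m)\cap D=\emptyset$.

Let $L$ be given by Lemma \ref{line} for the porosity constant of $K$ and for
$\beta$. Fix a small $\varepsilon>0$ and an integer $n>L^2/\varepsilon$. Put
$B_0=B\cap D$. By \eqref{disj}, no positive iterate of $B_0$ meets $D'$. So $B_0$
has an open neighborhood $G\subset D'$ such that $G,F(G),\dots,F^n(G)$ are
pairwise disjoint and $dX\neq0$ on $\overline G$.

For $0\le i\le n$, apply Lemma \ref{level} to the function $X\circ F^{-i}$ on
$F^i(G)$ and the compact set $F^i(B_0)$. Choose a neighborhood $G'$ of $B_0$ whose
$i$-th iterate is suitable for each $i$, and a compact neighborhood $G''$ of $B_0$
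in the interior of $G'$.

\smallskip
{\it The perturbation.}
Choose a smooth function $Y$ very $C^1$-close to $X$. Then choose $h$ as in Lemma
\ref{line}, for $K$, $V(Y)$ and a very small $\delta$. Put
\[ H_i=\Bigl(1-\frac in\Bigr)\id+\frac in\,h^{-1},\qquad
h_i=H_i\circ H_{i-1}^{-1}. \]
Then $h^{-1}=h_n\circ\dots\circ h_1$, $|h_i-\id|\le\delta$ and
$|h_i'-1|\le L^2/n<\varepsilon$.

Lemma \ref{level} gives diffeomorphisms $\varphi_i$ supported in $F^i(G)$, with
$\|d\varphi_i-\mathrm{Id}\|\le3\varepsilon$, such that the maps
$\psi_i=F^{-i}\circ\varphi_i\circ F^i$ satisfy, on $G'$,
\[ X\circ\psi_0=Y,\qquad X\circ\psi_i=h_i\circ X\quad(1\le i\le n). \]
Put $g=F\circ\varphi_n\circ\dots\circ\varphi_0$ and
$\psi=\psi_n\circ\dots\circ\psi_0$. The supports of the $\varphi_i$ are disjoint, so
$g$ is $C\varepsilon$-close to $F$ in the $C^1$-topology, with $C$ depending only on
$F$. Moreover, $g^i(G)=F^i(G)$ for $0\le i\le n$, and $g^{n+1}=F^{n+1}\circ\psi$ on
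$G$.

With $n$, $G$, $G'$ and $G''$ fixed, the choice of $Y$ and $\delta$ makes all the
$\varphi_i$ as $C^0$-close to the identity as we wish. In particular we may assume
that
\begin{equation}\label{conj}
X\circ\psi=h^{-1}\circ Y\quad\text{on }G''.
\end{equation}
We may also assume that $T(g,O,m)\cap D\subset\mathrm{int}\,G''$, because as $g\to F$
in the $C^0$-topology, points of this set can accumulate only on $B_0$.

\smallskip
{\it No tangency is left.}
Suppose that $y\in T(g,O,m)\cap D$, and let $w$ be a unit vector at $y$ with bounded
orbit. By \eqref{disj}, the $g$-orbit of $y$ meets $D'$ only at time $0$. Hence it
meets $F^i(G)=g^i(G)$ only at time $i$, for $0\le i\le n$. Thus $g=F$ near $g^j(y)$
whenever $j<0$ or $j>n$.

In the past, this gives $y\in A$ and $w\in E^u(y)$. In the future, the points
$F^j(\psi(y))$ and $g^j(y)$ are equal for $j>n$, and are at distance less than $b$
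for $0\le j\le n$. So $\psi(y)\in B$ and $d\psi(w)\in E^s(\psi(y))$. By \eqref{conj}
and Lemma \ref{leaves}, we get $Y(y)\in h(K)$ and $dY(w)=0$. Therefore
$Y(y)\in h(K)\cap V(Y)$, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{line}}

If an interval of length at most $1$ is cut into more than $3/c$ equal parts, one
part misses $K$. Iterating this, we find $C$ and $\alpha<1$, depending only on $c$,
such that for $\rho'\le\rho\le1$:
\begin{equation}\label{cover}
\begin{minipage}{0.8\textwidth}
the part of $K$ in an interval of length $\rho$ is covered by at most
$C(\rho/\rho')^\alpha$ intervals of length $\rho'$.
\end{minipage}
\end{equation}
Fix $\beta'\in(\beta,1)$ and a multiple $q$ of $4$ so large that
\[ C(2q/c)^\alpha\le q/4,\qquad q^{1-\beta'}>2. \]
Put $\rho_0=\min\{1,\delta/2\}$, $\rho_i=\rho_0q^{-i}$ and $\ell_i=c\rho_i/2$.

Remove from the convex hull of $K$ all the gaps of length at least $c\rho_i$. We call
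the remaining closed intervals {\it $i$-clusters}. They are at least $c\rho_i$ apart
and, by porosity, have length at most $\rho_i$. By \eqref{cover} with
$\rho'=\ell_{i+1}$, each $i$-cluster contains at most $q/4$ of the $(i+1)$-clusters.

Fix a large $n$, and let $W$ be the closed $\ell_n$-neighborhood of $V$. Its Lebesgue
measure is at most $C_V\ell_n^{1-\beta'}$, where $C_V$ does not depend on $n$. To each
$i$-cluster $\Gamma$, $i\le n$, we assign a closed interval $I(\Gamma)$ of length
$\ell_i$. For $i=0$, it has the same left endpoint as $\Gamma$.

Given $I(\Gamma)$, cut it into $q$ equal pieces. In at least $q/2$ of them, the density
of $W$ is at most twice its density in $I(\Gamma)$. Taking every other one of these, we
obtain $q/4$ pairwise non-adjacent pieces. Assign them to the $(i+1)$-clusters in
$\Gamma$, respecting the order.

In the interval assigned to an $n$-cluster, the density of $W$ is then at most
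\[ 2^nC_V\ell_n^{1-\beta'}/\ell_0=C_V\ell_0^{-\beta'}\bigl(2q^{\beta'-1}\bigr)^n. \]
This is less than $1$ for large $n$. An interval of length $\ell_n$ that meets
$\overline V$ is contained in $W$. So all these intervals miss $\overline V$.

Map each $n$-cluster $\Gamma$ into $I(\Gamma)$ by an affine map of slope $c/2$. Extend
affinely to the gaps between clusters, and with slope $1$ to the two half-lines. We
bound the slope on a gap.
\begin{itemize}
\item A gap between two $(i+1)$-clusters of one $i$-cluster has length in
$[c\rho_{i+1},\rho_i]$, and its image has length in $[\ell_{i+1},\ell_i]$. The slope
lies in $[c/(2q),\,q/2]$.
\item A gap between two $0$-clusters has length $\lambda\ge c\rho_0$, and its image has
length in $[\lambda-\ell_0,\lambda+2\rho_0]$. The slope lies in $[1/2,\,1+2/c]$.
\end{itemize}
So all slopes lie in $[L^{-1},L]$, with $L=2q/c$. The map moves points by at most
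$\rho_0$ and sends $K$ off $\overline V$. Convolution with a narrow bump function gives
$h$. \qed

\medskip
Choosing pieces of low density in this way is in the spirit of potential-function
strategies for Schmidt games.

\subsection{Proof of Lemma \ref{level}}

Take a smooth vector field $\xi$ with compact support in $G$, such that $\|\xi\|\le1$,
and $dY(\xi)\ge\|dY\|/2$ on a compact neighborhood $G_1$ of $B_0$. Let $\xi_t$ be its
flow. Take a smooth function $0\le\kappa\le1$ that is supported in the interior of $G_1$
and equals $1$ on a neighborhood $G'$ of $B_0$.

For small $\delta$ and $y$ near the support of $\kappa$, the equation
$Y(\xi_{\tau}(y))=Y(y)+\omega(y)$ has a unique small solution $\tau(y)$. It is of class
$C^1$, and $\tau=O(\sup|\omega|)$. Differentiating the equation gives
$\|d\tau\|\le2\varepsilon+o(1)$ as $\delta\to0$. The map
$\varphi(y)=\xi_{\kappa(y)\tau(y)}(y)$ has derivative
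$d\xi_{\kappa\tau}+\xi\otimes d(\kappa\tau)$, which is within $2\varepsilon+o(1)$ of the
identity. It is therefore the required diffeomorphism. \qed

\subsection{Proof of Lemma \ref{leaves}}

We use an adapted metric. Fix a small $a>0$ with $z\notin U_{2a}$, such that $U_{2a}$
carries thin stable and unstable cone fields. Fix $\rho>0$ much smaller than $a$. A
{\it u-curve} is a curve tangent to the unstable cones. For maps near $f$, a point whose
forward (backward) orbit stays in $U_a$ has a local stable (unstable) manifold of size
$\rho$.

In case (a), the semi-uniform subadditive ergodic theorem \cite{SS} gives $\ell$ such
that $\|df^\ell|_{E^s}\|\,\|df^\ell|_{E^u}\|<1$ on $\Lambda$. We then take $a$, $\rho$
and the cones small enough for the following to hold, for all $F$ near $f$.
\begin{itemize}
\item[($*$)] There are $\theta<1$ and a function
$\lambda:U_a\to[\lambda_0,\lambda_1]\subset(1,\infty)$ such that, if
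$x,\dots,F^\ell(x)\in U_a$, then in the chart of size $\rho$ at $x$ the map $F^\ell$
stretches u-curves by at most $\lambda(x)$, and its graph transform multiplies the
uniform distance between two u-curves by at most $\theta/\lambda(x)$.
\end{itemize}
One takes $\lambda(x)$ slightly larger than $\|df^\ell|_{E^u}\|$ at a nearby point of
$\Lambda$.

\medskip
{\it Step 1: escaping arcs.}
We claim that there are $b,\rho_1>0$ with the following property, for all $F$ near $f$.
Every u-curve that extends by length $\rho$ on both sides of a point of $U_{3b}$ contains
an arc of length $\rho_1$, each point of which has a forward iterate outside $U_a$.

Take $x\in\Lambda$ with $\omega$-limit set $\Lambda$, and $j_0$ such that
$x,\dots,f^{j_0}(x)$ is $b$-dense in $\Lambda$. If $b$ is much smaller than $\rho$, the
curve crosses $W^s_\rho(f^j(x))$ for some $j\le j_0$. Choose $k\geq0$ and $x'\in\Lambda$
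with $f^{-k}(z)\in W^u_{\rho/2}(x')$. Choose a large $n$ with $f^n(x)$ very close to $x'$.
By the inclination lemma, the $(n-j)$-th iterate of the curve passes very close to
$f^{-k}(z)$, uniformly in the curve. So an iterate of order at most $n+k$ passes close to
$z\notin U_{2a}$. The order is bounded, so the claim follows for all $F$ near $f$.

In case (b) we choose $b$ so that the claim also holds for $f^{-1}$.

\medskip
{\it Step 2: the two families of graphs.}
Take coordinates $(v,t)\in\R^{\dim N-1}\times\R$ centered at $z$, in which
$E^s(z)=\{t=0\}$ and $E^u(z)$ is the $v_1$-axis. Let $m$ be so large that
$f^j(z)\in U_b$ for $|j|\ge m$, and that $df^m(\partial_t)$ is in the interior of the
unstable cone. In case (b), let also $df^{-m}(\partial_t)$ be in the interior of the stable
cone. Choose a small $r>0$, and then much smaller neighborhoods $D\subset\mathrm{int}\,D'$
satisfying \eqref{disj}.

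Local invariant manifolds depend continuously on the point and on the map. So, for $F$ near
$f$, the stable manifold of each $y\in B$ contains a graph $t=\sigma(v)$, $|v|\le r$, of
small slope through $y$, whose iterates of order $j\ge m$ lie in $U_{3b}$. Two such graphs
are equal or disjoint. We label them $\sigma_k$, where $k=\sigma_k(0)$, and let $K$ be the
compact set of labels.

Similarly, the unstable manifold of each $y\in A$ contains a graph over $|v_1|\le r$ through
$y$. Let $\mathcal A$ be the family of these curves. Since $F$ is smooth, $\mathcal A$ is
bounded in $C^q$ for every $q$. From now on, constants may depend on $F$.

\medskip
{\it Step 3: $K$ is porous.}
Let $k\in K$. For large $j$, let $I_j$ be the interval of the $t$-axis around $k$ that $F^j$
maps onto a u-curve extending by $\rho$ on both sides of $F^j(0,k)$. Since $F$ is $C^2$, the
iterates of $I_j$ have bounded curvature and $F^j$ has bounded distortion on $I_j$. So both
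halves of $I_j$ have length comparable to $\|dF^j(0,k)\partial_t\|^{-1}$. By Step 1, $I_j$
contains an interval of comparable length that misses $K$. The lengths $|I_j|$ tend to $0$
with bounded successive ratios, and all these bounds are uniform in $k$. Hence $K$ is porous.

\medskip
{\it Step 4: the function $X$.}
This is the classical $C^1$-regularity of a stable lamination of codimension one. We recall
the argument, since $\Lambda$ need not be locally maximal.

Put $e_j(v,k)=\|dF^j(v,\sigma_k(v))\partial_t\|$. The orbits of two points of one graph
approach each other exponentially, and so do the images of the direction $\partial_t$. Hence
$e_j(0,k)/e_j(v,k)$ converges uniformly to a continuous function $J(v,k)>0$. We claim that
\begin{equation}\label{holo}
\frac{\sigma_{k'}(v)-\sigma_k(v)}{k'-k}-J(v,k)\to0
\quad\text{uniformly as }k'-k\to0.
\end{equation}
Let $I_0$ and $I_v$ be the vertical segments between the two graphs, above $0$ and $v$. Fix a
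small $\eta>0$, and let $j$ be the first time at which $F^j(I_0)$ has length at least $\eta$.
Then $j\to\infty$ as $k'-k\to0$.

The endpoints of $F^i(I_v)$ are exponentially close to those of $F^i(I_0)$. So $F^i(I_v)$
remains a short u-curve for $m\le i\le j$. At time $j$ the two curves have bounded curvature
and length $O(\eta)$, and their endpoints are $o(1)$-close. The ratio of their lengths is thus
$1+O(\eta)+o(1)$. The distortion of $F^j$ on each segment is $1+O(\eta)$. This proves
\eqref{holo}.

By \eqref{holo}, the function equal to $k$ on the graph of $\sigma_k$, together with the
$1$-form $(dt-d\sigma_k)/J$, satisfies Whitney's $C^1$ condition on the compact union of the
graphs. Whitney's extension theorem gives $X$, which proves item 1.

\medskip
{\it Step 5: counting unstable leaves.}
We show that, for some $\beta<1$ and all small $\eta$, the family $\mathcal A$ is covered by at
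most $C\eta^{-\beta}$ sets of diameter $C\eta$ in the uniform metric.

In case (b), apply Steps 3 and 4 to $F^{-1}$. The curves of $\mathcal A$ are labelled by a porous
set and depend on the label in a Lipschitz way. So the bound follows from \eqref{cover}.

In case (a), fix finitely many u-curves $\gamma_1,\dots,\gamma_p$ such that the chart of size
$\rho$ at any point of $U_{2b}$ is crossed by one of them. For $y\in A$ put
\[ x_i=F^{-m-\ell i}(y),\qquad \Pi_n=\lambda(x_1)\cdots\lambda(x_n), \]
and let $n$ be the first integer with $\theta^n/\Pi_n\le\eta$. Then $n$ lies between two positive
multiples of $\log(1/\eta)$. Hence
\[ \Pi_n\le\lambda_1\theta^{n-1}/\eta\le C\eta^{-\beta_0} \]
for some fixed $\beta_0<1$.

Take a curve $\gamma_i$ that crosses the chart at $x_n$. Apply the graph transform $n$ times, and
then apply $F^m$. By ($*$) and the contraction of the cones, we obtain an arc $I\subset\gamma_i$
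whose image under $F^{m+\ell n}$ is a graph over $|v_1|\le r$, at distance at most $C\eta$ from the
curve of $\mathcal A$ through $y$. Also by ($*$), the length of $I$ is at least
$1/(C\Pi_n)\geq\eta^{\beta_0}/C'$.

For given $n$ and $i$, two such arcs that meet are equal, since both are mapped onto graphs over
the same interval. So there are at most $C\eta^{-\beta_0}$ of them. There are $O(\log(1/\eta))$
values of $n$, so any $\beta\in(\beta_0,1)$ works.

\medskip
{\it Step 6: counting critical values.}
We follow Yomdin's quantitative Sard argument \cite{Y}. Fix $q\geq2$. The functions
$Y\circ\gamma$, $\gamma\in\mathcal A$, are bounded in $C^q$. By Step 5 they fall into
$C\eta^{-\beta}$ groups of uniform diameter $C\eta$. Cut $[-r,r]$ into intervals of length
comparable to $\eta^{1/q}$.

Fix a group and one of these intervals. Let $\pi$ be a Taylor polynomial of degree $q-1$, on this
interval, of one member of the group. Every member $\phi$ satisfies $|\phi-\pi|\le C\eta$ and
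$|(\phi-\pi)^{(q)}|\le C$ there. By the interpolation inequality for derivatives,
$|\phi'-\pi'|\le C\eta^{1-1/q}$.

The critical points of $\phi$ therefore lie in the set $\{|\pi'|\le C\eta^{1-1/q}\}$. This set has
at most $2q$ components, and $\pi$ varies by at most $C\eta$ on each. So the critical values of all
members of the group, on this interval, lie in $2q$ intervals of length $C\eta$.

Altogether, $V(Y)$ is covered by $C\eta^{-\beta-1/q}$ intervals of length $C\eta$, where $C$ depends
on $q$ and $Y$. Since $q$ is arbitrary, item 2 follows. \qed

\section{Strong connections and invariant submanifolds}\label{strong}

\subsection{Strategy for the proof of Proposition \ref{p-strong}}

We must replace an arbitrary strong stable connection by one at a periodic point. For a pair
$x\neq y$ in $Z$ with $y\in W^{ss}(x)$, write $x_n=f^n(x)$, $y_n=f^n(y)$ and $r_n=d(x_n,y_n)$.

\begin{lemma}\label{fast}
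If $d(f^k(y_n),y_n)\le Cr_n$ for some $k\ge1$, some $C$ and all large $n$, then $y\in W^{ss}(Q)$
for a periodic point $Q\in\Lambda$.
\end{lemma}

\begin{proof}
The numbers $r_n$ decay exponentially, so $y_{kn}$ converges to a periodic point $Q\in\Lambda$. The
orbit of $x$ is also asymptotic to that of $Q$. Hence $\limsup\frac1n\log r_n\le\chi_{s-1}(Q)$.
Summing the tail of the series gives the same bound for $d(y_n,f^n(Q))$. By domination,
$\chi_{s-1}(Q)<\chi_s(Q)$, so $y\in W^{ss}(Q)$.
\end{proof}

We claim that one of the following occurs.
\begin{enumerate}
\item[(A)] There is a connection $(x,y)$ with $x\in\Lambda$, such that $x$ is periodic or
$y\notin\Lambda$.
\item[(B)] There is a connection $(x,y)$ in $\Lambda$, such that $y$ is on the strong stable
manifold of no periodic point of $\Lambda$.
\end{enumerate}
Indeed, a connection with exactly one point in $\cO(z)$ gives (A). If both points are in $\cO(z)$,
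say $x=f^k(y)$ with $k\geq1$, then Lemma \ref{fast} gives (A). If both are in $\Lambda$ and (B)
fails, they lie on some $W^{ss}(Q)$ and one of them differs from $Q$, which again gives (A).

\subsection{Proof of Proposition \ref{p-strong} in case (A)}

We use Hayashi's connecting lemma \cite{H} in the form of \cite{WX}. Given a non-periodic point $y$
and a neighborhood $\mathcal V$ of $f$, there is $n$ such that every neighborhood $W$ of $y$ contains
a neighborhood $W'$ with the following property. Put $\Delta=\bigcup_{j=0}^nf^{-j}(W)$, and let
$p,p'\notin\Delta$. If the forward orbit of $p$ and the backward orbit of $p'$ meet $W'$, then $p'$ is
on the forward orbit of $p$ for some $g\in\mathcal V$ equal to $f$ outside $\Delta$.

In case (A) the point $y$ is not periodic. Let $\Gamma=\cO(x)$ if $x$ is periodic, and
$\Gamma=\Lambda$ otherwise. The compact set $\Gamma'=\Gamma\cup\{y_j:j\ge1\}$ contains none of
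$y,\dots,f^{-n}(y)$. Choose $W$ so that $\overline\Delta$ misses $\Gamma'$.

If $x$ is periodic, put $R=x$. Otherwise, let $R$ be a periodic point very close to $x$ whose orbit is
very close to $\Lambda$. By continuity of the strong stable manifolds, $W^{ss}(R)$ contains a point
$y'\in W'$ whose positive iterates stay close to $\Gamma'$, hence outside $\overline\Delta$. Put
$p'=f(y')$.

By (H) and the inclination lemma, $W^u(\cO(R))$ accumulates on all of $W^u(\Lambda)\supset Z$. So it
contains a point $p$ close to $\cO(R)$ whose backward orbit misses $\overline\Delta$ and whose forward
orbit meets $W'$. For the resulting $g$, the point $p'$ lies in $W^{ss}(f(R))\cap W^u(\cO(R))$ and not
in $\cO(R)$. By (H), $R$ is homoclinically related to $P(g)$. This is (S). \qed

\subsection{Proof of Proposition \ref{p-strong} in case (B)}

We push $y_n$ across $W^{ss}(x_n)$ and apply the intermediate value theorem. Arguments of this type
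are used in \cite{CP}.

Let $B_n$ be the ball of radius $2r_n$ about $y_n$. For every $k$, there are arbitrarily large $n$ such
that $f^j(B_n)\cap B_n=\emptyset$ for $0<j\le k$. Otherwise we would have
$d(f^{k!}(y_n),y_n)\le Cr_n$ for all large $n$, and Lemma \ref{fast} would contradict (B).

Pass to a subsequence along which the first return time $k_n$ of $B_n$ to itself tends to infinity. We
may assume that $y_n\to a\in\Lambda$ and that, in an exponential chart at $a$, $(x_n-y_n)/r_n$ tends to
a unit vector $p\in E^{ss}(a)$. Let $e$ be a unit vector of the line $E^s(a)\cap F(a)$. Let $\kappa$ be a
bump function on $T_aM$, supported in the ball of radius $1/2$, with $\kappa(0)=1$. For a small
$\varepsilon>0$ and $|t|\le\varepsilon$, put
\[ \varphi_{t}(\zeta)=\zeta+t\,r_n\,\kappa\Bigl(\frac{\zeta-y_n}{r_n}\Bigr)e,
\qquad g_t=\varphi_t\circ f. \]
Then $g_t$ is $C\varepsilon$-close to $f$ in the $C^1$-topology, and $C\varepsilon r_n$-close in the
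$C^0$-topology.

Let $x^t$ and $y^t$ be the hyperbolic continuations of $x_n$ and $y_n$. By Lipschitz shadowing, their
orbits stay within $C\varepsilon r_n$ of the original ones. In particular $x^t,y^t\in B_n$. We claim that,
for fixed $t$ and $n\to\infty$,
\begin{equation}\label{move}
y^t=y_n+r_n(te+o(1)),\qquad x^t=x_n+o(r_n).
\end{equation}
Let $(w_j)_{j\in\mathbb Z}$ be any limit of the sequences $(g_t^j(y^t)-f^j(y_n))/r_n$. It is bounded. Since
$k_n\to\infty$, it satisfies
\[ w_{j+1}=df(w_j)\quad(j\ne-1),\qquad w_0=w+t\kappa(w)e,\quad\text{where }w=df(w_{-1}). \]
Boundedness forces $w\in E^u(a)$ and $w_0\in E^s(a)$. As $e\in E^s(a)$, we get $w=0$ and $w_0=te$. For
$x^t$ the equation at time $0$ is $w_0=w+t\kappa(p+w)e$, which gives $w=0$ and $w_0=0$. This proves
\eqref{move}.

Use coordinates along $E^{ss}(a)\oplus\R e\oplus E^u(a)$. Let $x'$ be a point near $a$ whose $g_t$-orbit is
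close to $\Lambda$, and let $y'\in W^s_{loc}(x')$ be near $a$. Let $y''$ be the point of $W^{ss}_{loc}(x')$
with the same $E^{ss}(a)$-coordinate as $y'$, and let $\Theta_t(x',y')$ be the $e$-coordinate of $y'-y''$.
This function is continuous. Since $W^s_{loc}(x')$ is a graph over $E^s(a)$, it vanishes exactly when
$y'\in W^{ss}_{loc}(x')$.

On $B_n$, the first $k_n-1$ iterates of $g_t$ are those of $f$. So the tangent spaces of
$W^{ss}_{loc}(x^t)$ at points of $B_n$ converge to $E^{ss}(a)$. With \eqref{move}, this gives
\[ \Theta_t(x^t,y^t)=r_n(t+o(1))\qquad\text{for }t=\pm\varepsilon. \]
Fix $n$ so large that these two values have opposite signs.

Now take a periodic orbit very close to $\Lambda$ in the Hausdorff topology, and points $R_1$ and $R_2$ on
it very close to $x_n$ and $y_n$. Let $R_1^t$ and $R_2^t$ be their continuations, and put
$\zeta^t=W^s_{loc}(R_1^t)\cap W^u_{loc}(R_2^t)$. The pair $(R_1^t,\zeta^t)$ is as close as we like to
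$(x^t,y^t)$, uniformly in $t$. Hence $\zeta^t\ne R_1^t$ for all $t$, and $\Theta_t(R_1^t,\zeta^t)$ vanishes
for some $t$. For this $t$, the point $\zeta^t$ lies in $W^{ss}(R_1^t)\cap W^u(\cO(R_1^t))$ and not in
$\cO(R_1^t)$. By (H), $R_1^t$ is homoclinically related to $P(g_t)$. Since $\varepsilon$ is arbitrary, (S)
holds. \qed

\subsection{Proof of Proposition \ref{p-lift}}

Let $S_0$ be a neighborhood of $Z$ in $S$ with $f(S_0)\subset S$. There is a neighborhood $W$ of $Z$ in $M$
such that the following holds for all $g$ near $f$ with $g(S_0)\subset S$.
\begin{itemize}
\item[($**$)] Every full $g$-orbit in $W$ lies in $S$, and every bounded $dg$-orbit over it is tangent to $S$.
\end{itemize}
Indeed, take a $C^1$ tubular neighborhood of $S$. Since $g(S_0)\subset S$, the normal components of the points
of the orbit satisfy $w_{j+1}=A_jw_j$, where $A_j$ is close to the map induced by $df$ on $TM/TS$ at a nearby
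point of $Z$. This normal cocycle is hyperbolic over $Z$, and its cone fields persist for the sequence $(A_j)$.
So the only bounded solution is zero. The same argument applies to the normal components of tangent vectors.

For $g=f$, ($**$) shows that a vector tangent at $z$ to both invariant manifolds is tangent to $S$. So $z$ is a
tangency point for $f|_S$.

Assume that it is removable for $f|_S$, with neighborhood $O_S$. Choose a compact neighborhood $O\subset W$ of
$\Lambda$ with $O\cap S\subset O_S$. Given $m$, let $m'\ge m$ be large enough to absorb the change of metric on
$S$, and let $D_S$ correspond to $m'$. Choose a small neighborhood $D$ of $z$ in $M$ with $D\cap S\subset D_S$,
whose iterates of order $|j|\le m$ lie well inside $W$.

Let $f|_S\circ\varphi$ be a perturbation with $T(f|_S\circ\varphi,O_S,m')\cap D_S=\emptyset$. Using the tubular
neighborhood and a fixed cut-off function, extend $\varphi$ to a diffeomorphism $\Phi$ of $M$ that tends to the
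identity with $\varphi$. Put $g=f\circ\Phi$. The orbit of any point of $T(g,O,m)\cap D$ lies in $W$. By ($**$),
such a point would belong to $T(f|_S\circ\varphi,O_S,m')\cap D_S$. Hence $T(g,O,m)\cap D=\emptyset$. \qed

\section{The index set of a wild class}\label{indexset}

We say that a non-decreasing vector $\chi'$ is {\it flatter} than $\chi$ if
$\chi'_1+\dots+\chi'_i\ge\chi_1+\dots+\chi_i$ for all $i$, with equality for $i=d$. We use the following
results of \cite{BB} (Theorems 3 and 1, with the complements stated in its introduction). Let $\gamma_n$ be
periodic orbits of diffeomorphisms $f_n\to f$, with periods tending to infinity.
\begin{enumerate}
\item[(i)] If the measures on $\gamma_n$ converge to an ergodic measure $\mu$, then there are $g_n\to f$ that
preserve $\gamma_n$ and give it the vector $\chi(\mu)$.
\item[(ii)] Assume that the $\gamma_n$ are hyperbolic and converge in the Hausdorff topology to a set with no
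dominated splitting. Let $\chi'$ be flatter than $\chi(\gamma_n)$, with no zero entry and with the same number
of positive entries. Then the derivative along $\gamma_n$ is joined to a cocycle with vector $\chi'$ by a path of
hyperbolic cocycles whose diameter tends to $0$.
\end{enumerate}
By Gourmelon's Franks' lemma \cite{G2}, the endpoint of such a path is realized by a $C^1$-small perturbation that
keeps a given homoclinic relation of $\gamma_n$; see \cite[Section 3.2]{Sh1}.

\begin{lemma}\label{flat}
Let $f$ be generic, and let $Q$ be a saddle such that $H(Q)$ has no dominated splitting. Let $\chi'$ be flatter
than $\chi(Q)$, with no zero entry and with the same number of positive entries. Then $\chi'$ is a limit of vectors
of saddles homoclinically related to $Q$.
\end{lemma}

\begin{proof}
The class $H(Q)$ is non-trivial, so it is a Hausdorff limit of horseshoes containing $Q$. In each horseshoe, choose
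periodic orbits that converge to it in the Hausdorff topology, and whose measures converge to the measure on
$\cO(Q)$. Apply (i) and (H), and take a diagonal sequence. We obtain $f_n\to f$ and periodic orbits
$\gamma_n\to H(Q)$, homoclinically related to $Q(f_n)$, with vector $\chi(Q)$. By (ii) and Gourmelon's lemma, a further
small perturbation gives $\gamma_n$ the vector $\chi'$ and keeps the homoclinic relation. We conclude by $(\cR_4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
A point of index $k$ expands a $k$-volume and contracts a $(d-k)$-volume, so the condition is necessary.

Conversely, suppose that $Q\in H(P)$ expands a $k$-volume and has index $j<k$. Then $j\ge1$, $s:=d-j\ge2$, and
$H(Q)=H(P)$ by $(\cR_1)$. We show that $H(P)$ contains a point of index greater than $j$ that expands a $k$-volume.

The sum $\Sigma$ of the $j+1$ largest exponents of $Q$ is positive, because the other exponents are negative and
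$j+1\le k$. For $0\le\delta<|\chi_s(Q)|$, put
\[ \chi^\delta=\Bigl(\chi_1(Q),\dots,\chi_{s-1}(Q),\,-\delta,\,
\frac{\Sigma+\delta}{j},\dots,\frac{\Sigma+\delta}{j}\Bigr). \]
This vector is flatter than $\chi(Q)$, and its $k$ largest entries have the same sum as those of $\chi(Q)$. Let
$\mathcal L$ be the closure of the set of vectors of periodic points in $H(P)$. By Lemma \ref{flat},
$\chi^\delta\in\mathcal L$ for $\delta>0$, and hence $\chi^0\in\mathcal L$.

Lemma \ref{flat} with a small $\delta$ also gives a saddle homoclinically related to $Q$ with $\chi_s+\chi_{s+1}>0$. By
Lemma \ref{bcdg}, $(\cR_4)$ and $(\cR_1)$, the class then contains a saddle $R$ of index $j+1$. By $(\cR_3)$,
\[ (1-t)\chi^0+t\chi(R)\in\mathcal L\qquad(0\le t\le1). \]
For small $t>0$, the $s$-th entry of this vector is positive, and so is the sum of its $k$ largest entries. A periodic
point of $H(P)$ with a nearby vector has index greater than $j$ and expands a $k$-volume.

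Repeating this step, we find a point of index at least $k$ in $H(P)$. The same argument for $f^{-1}$, starting from a
point that contracts a $(d-k)$-volume, gives a point of index at most $k$. By $(\cR_3)$, $k\in\ind(H(P))$.

Finally, a volume-expanding point of index $j$ expands a $k$-volume for every $k$, and contracts a $(d-k)$-volume for
$j\le k\le d-1$. This gives the last assertion.
\end{proof}

\end{document}
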